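# The Eyring–Kramers law for the Ising model on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the metastable transition time and the spectral gap of Ising Glauber dynamics on a random $d$-regular graph at fixed temperature. The result holds for every $d\ge3$, every temperature between the uniqueness and reconstruction thresholds, and every field for which a metastable phase exists. The exponent is the Bethe free energy barrier. The prefactor is an explicit random product over the short cycles of the graph, divided by the unstable eigenvalue of the linearized dynamics on the infinite tree. At zero field the temperature range is optimal.

## 1. Introduction

### 1.1 Previous results

A central goal in metastability is an Eyring–Kramers formula, which gives the mean transition time up to a factor $1+o(1)$. For spin systems at fixed temperature and large volume, such formulas are known for mean-field models, where the dynamics reduces exactly or approximately to a few order parameters [BEGK, BBI]. Much less is known on random graphs.

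*Dense graphs.* Den Hollander and Jovanovski [dHJ] found the transition time on dense Erdős–Rényi graphs up to a polynomial factor. Bovier, Marello and Pulvirenti [BMP] reduced the error to an unidentified tight random factor, for a particular initial law. Bovier, den Hollander, Marello, Pulvirenti and Slowik [BdHMPS] extended this to inhomogeneous dense couplings. These proofs compare the system with a mean-field model, which is not possible at bounded degree.

*Sparse graphs.* The limit $\beta\to\infty$ on a fixed graph is treated in [Do, DdHJN]. At fixed temperature on random regular graphs, exponential lower bounds on the mixing time appear in [GM, CvdHK]. Fast mixing within one phase is proved in [GS, GSS, PS].

The strongest results on the barrier are due to Gheissari, Perkins and Yap [GPY]. They compute the partition function at fixed magnetization within a factor $e^{o(n)}$, up to the reconstruction threshold. This gives the lower bound $e^{n(\Delta-o(1))}$ on the transition time, with $\Delta$ as below. At zero field they also show, using [BBD], that there is only one exponentially small eigenvalue when $\beta<1/(8\sqrt{d-1})$. That condition meets the low-temperature regime only for large $d$, and the errors are again $e^{o(n)}$.

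To my knowledge, the prefactor was not known for any $d$, even in order of magnitude. For small $d$ the exponential rate was also open.

### 1.2 The model

Fix $d\ge3$, $\beta>0$ and $h\in\mathbb R$, and put $\theta=\tanh\beta$. Let $G$ be a uniformly random simple $d$-regular graph on $n$ vertices. For $\sigma\in\{\pm1\}^n$ set
$$w(\sigma)=\exp\Big(\beta\sum_{uv\in G}\sigma_u\sigma_v+h\sum_v\sigma_v\Big),\qquad m(\sigma)=\frac1n\sum_v\sigma_v,\qquad S_v=\sum_{u\sim v}\sigma_u .$$

In the dynamics $(\xi_t)_{t\ge0}$, the spin at $v$ flips to $\pm1$ at rate $c_\pm(S_v)>0$. We assume that $c_+(S)/c_-(S)=e^{2(\beta S+h)}$, that $c_+$ is nondecreasing, and that $c_-$ is nonincreasing. This covers Metropolis and heat-bath rates. Let $Q_v$ be the conditional expectation given all spins except $\sigma_v$. The generator is
$$\mathcal L=-\sum_v r_v\partial_v,\qquad \partial_v=1-Q_v,\qquad r_v=c_+(S_v)+c_-(S_v).$$
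We write $\mathbf P_\sigma,\mathbf E_\sigma$ for the dynamics on a given graph, and $\ominus,\oplus$ for the constant configurations.

**Tree measures.** Let $\mathbb T$ be the $d$-regular tree with root $o$, and let $\psi(x)=\operatorname{artanh}(\theta\tanh x)$. For $m\in(-1,1)$, let $x_m$ solve $m=\tanh(x+\psi(x))$. Let $\nu_m$ be the Markov chain indexed by $\mathbb T$ with edge law $\gamma_m(s,t)\propto e^{\beta st+x_m(s+t)}$. It has magnetization $m$, it is a Gibbs measure for the field $h_m$, and its transition matrix has second eigenvalue $\theta_m$, where
$$h_m=x_m-(d-1)\psi(x_m),\qquad \theta_m=\psi'(x_m)\in(0,\theta].$$
Differentiation gives
$$\frac{dh_m}{dm}=\frac1{\chi_m},\qquad \chi_m=\frac{(1-m^2)(1+\theta_m)}{1-(d-1)\theta_m}.$$

Suppose $(d-1)\theta>1$, and let $h_c>0$ be the local maximum value of $m\mapsto h_m$. For $|h|<h_c$, the equation $h_m=h$ has three solutions $m_-<m_*<m_+$. The corresponding eigenvalues satisfy $(d-1)\theta_\pm<1<(d-1)\theta_*$. We call $\nu=\nu_{m_*}$ the *saddle*. The *Bethe barrier* is
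$$\Delta=\int_{m_-}^{m_*}(h_m-h)\,dm>0 .$$

**The unstable eigenvalue.** Call a local function $g$ on $\{\pm1\}^{\mathbb T}$ *symmetric* if it is invariant under the automorphisms fixing $o$. Let $g_v$ be its translate to $v$. For the formal sum $F=\sum_vg_v$, the function $\partial_oF$ is local, and $\mathcal LF$ is a formal sum of the same kind. Define
$$\mathcal D(F,F')=\nu(r_o\,\partial_oF\,\partial_oF'),\qquad \lambda=\sup_{F:\ \mathcal D(F,F)>0}\frac{\mathcal D(F,\mathcal LF)}{\mathcal D(F,F)}. \tag{1.1}$$
For a single local function in place of $F$, the analogous ratio would be nonpositive. For extensive sums, we will show that the supremum is positive.

**Cycles.** The numbers of $k$-cycles of $G$, $k\ge3$, converge to independent Poisson variables $N_k$ with means $\ell_k=(d-1)^k/2k$. With $N_1=N_2=0$, put
$$W(\vartheta)=\prod_{k\ge1}(1+\vartheta^k)^{N_k}e^{-\ell_k\vartheta^k}.$$
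This product converges a.s. to a positive limit when $(d-1)\vartheta^2<1$.

### 1.3 Results

**Theorem 1.** *Let $d\ge3$, $\frac1{d-1}<\tanh\beta<\frac1{\sqrt{d-1}}$ and $|h|<h_c$. Fix $b\in(m_*,m_+)$, and let $\tau$ be the hitting time of $\{m\ge b\}$. Then $0<\lambda<\infty$, and the following hold as $n\to\infty$.*

*(i) Jointly with the cycle counts,*
$$e^{-n\Delta}\,\mathbf E_\ominus\tau\ \xrightarrow{\ \mathrm{law}\ }\ \frac{2\pi}{\lambda}\sqrt{\frac{(d-1)\theta_*-1}{1-(d-1)\theta_-}}\ \frac{W(\theta_-)}{W(\theta_*)}.$$

*(ii) For every $t>0$, $\mathbf P_\ominus(\tau>t\,\mathbf E_\ominus\tau)\to e^{-t}$ in probability.*

*(iii) Let $h\ge0$. Put $\iota=1$ if $h>0$ and $\iota=2$ if $h=0$. Let $\bar d(t)=\max_{\sigma,\sigma'}\|\mathbf P_\sigma(\xi_t\in\cdot)-\mathbf P_{\sigma'}(\xi_t\in\cdot)\|_{TV}$. Then, in probability,*
$$\mathrm{gap}(\mathcal L)\cdot\mathbf E_\ominus\tau\to\iota,\qquad \bar d(t\,\mathbf E_\ominus\tau)\to e^{-\iota t}\quad(t>0).$$

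The prefactor is not concentrated: each $k$-cycle shortens the transition time by the factor $(1+\theta_-^k)/(1+\theta_*^k)$.

At zero field, even the exponent in (i) fails beyond the reconstruction threshold.

**Proposition 2.** *If $h=0$ and $\tanh\beta>1/\sqrt{d-1}$, there is $c>0$ such that $\mathbf P_\ominus(\tau\le e^{n(\Delta+c)})\to0$ in probability.*

### 1.4 Method and conventions

The drift of any local statistic involves statistics of larger range, so the magnetization is not even approximately Markov. Near the saddle the limiting process is infinite-dimensional. We find its unstable direction by showing that every observable is a divergence up to a small error (Section 4). This is in the spirit of Varadhan's non-gradient method [Va]. It yields an almost harmonic function (Section 5).

We must also show that the chain is not trapped after leaving the saddle. We dominate it by a chain with an almost flat free energy, and we exclude traps for that chain through a rigidity lemma for Gibbs measures on near-Ramanujan graphs (Sections 3 and 7). No mixing estimate at fixed magnetization is needed. The last step uses resolvents, as in [LMS].

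Put $\kappa=(d-1)\theta^2$. We assume $\kappa<1$, except in Lemmas 2.1 and 2.2 and in the proof of Proposition 2.

Expectations $\mathbb E$ over the graph are taken in the configuration model. That model is simple with probability bounded below, so statements holding with high probability (whp), and $o_P$ and $O_P$ estimates, transfer to $G$. The dynamics is only run on simple graphs.

The *empirical field* $\rho_\sigma$ is the law of the lift of $\sigma$ under a uniformly random covering map $\mathbb T\to G$. It is invariant under $\mathrm{Aut}(\mathbb T)$. For symmetric $g$, lifting defines $g_v(\sigma)$ for each $v\in G$, and $n\rho_\sigma(g)=\sum_vg_v(\sigma)$. We fix a metric $\mathrm{dist}$ for weak convergence of measures on $\{\pm1\}^{\mathbb T}$.

A vertex is *good* if a ball around it is a tree, the radius being a constant large enough for the local functions at hand. All but $O_P(1)$ vertices are good.

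We also use the following elementary bound. If a chain with stationary measure $\mu$ has jump rate at most $Cn$, and $\tau_A$ is the hitting time of $A$, then
$$\sum_\sigma\mu(\sigma)\mathbf P_\sigma(\tau_A\le t)\le(1+Cnt)\,\mu(A). \tag{1.2}$$

## 2. Partition functions at fixed magnetization

Let $Z(m)=\sum_{m(\sigma)=m}w(\sigma)$, and define
$$\phi(m)=\frac d2\log\sum_{s,t}e^{\beta st+x_m(s+t)}-(d-1)\log\big(2\cosh(x_m+\psi(x_m))\big)+(h-h_m)m .$$
Then $\phi'=h-h_m$ and $\phi''=-1/\chi_m$. Put $V=\phi-\phi(m_*)$, so that $\Delta=V(m_-)$.

**Lemma 2.1.** *For all attainable $m\in(-1,1)$, $\mathbb EZ(m)\le(dn+1)e^{n\phi(m)}$. Uniformly on compact subsets of $(-1,1)$,*
$$\mathbb EZ(m)\sim e^{n\phi(m)}\sqrt{\frac{2}{\pi n(1-m^2)(1+\theta_m)}} .$$

*Proof.* Let $\gamma$ be a positive symmetric law on pairs of labels from a finite set, with marginal $p$. Put
$$w_\gamma(\sigma)=\prod_vp(\sigma_v)\prod_{uv}\frac{\gamma(\sigma_u,\sigma_v)}{p(\sigma_u)p(\sigma_v)}.$$
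Let $P_N(p')$ be the probability that $N$ independent labels with law $p$ have empirical law $p'$. Let $P^\gamma(p')$ be the same probability for the $dn$ labels in $dn/2$ independent $\gamma$-pairs. Generate the graph by listing the half-edges in random order and pairing consecutive ones. This gives
$$\mathbb E\sum_{\sigma\text{ with empirical law }p'}w_\gamma(\sigma)=\frac{P_n(p')\,P^\gamma(p')}{P_{dn}(p')}. \tag{2.1}$$

Take $\gamma=\gamma_m$ and $p'=p$. On $\{m(\sigma)=m\}$ we have $w=e^{n\phi(m)}w_\gamma$. The first claim follows from $P_{dn}(p)\ge1/(dn+1)$. The second follows from the local limit theorem, because pairing multiplies the variance by $1+\theta_m$. ∎

The two constant configurations have weight at most a constant times that of their neighbours, so they never need separate treatment.

Let $\hat{\mathbb P}_m$ be the law of $(G,\sigma)$ proportional to $\mathbb P(G)w(\sigma)1_{m(\sigma)=m}$.

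**Lemma 2.2.** *For each local $g$ there are $C,c>0$ such that, uniformly for $m$ in a compact set and $t\ge0$,*
$$\hat{\mathbb P}_m\big(\sqrt n\,|\rho_\sigma(g)-\nu_m(g)|>t\big)\le Ce^{-ct^2}.$$

*Proof.* Let $\gamma$ be the empirical law of the spins on directed edges. It is distributed as the symmetrized empirical law of $dn/2$ independent $\gamma_m$-pairs, conditioned on its marginal. By Stirling's formula, $\sqrt n|\gamma-\gamma_m|$ has uniformly sub-Gaussian tails.

Given $\sigma$ and $\gamma$, the graph can be generated as follows. Fix $dn/2$ pairs of signed slots with the prescribed types. Assign the plus and minus half-edges to slots of their own sign by two independent uniform permutations. Write $\mathbb E_\gamma$ for expectation over these permutations. Exploring a bounded ball gives
$$\mathbb E_\gamma\,\rho_\sigma(g)=\nu^\gamma(g)+O(1/n), \tag{2.2}$$
where $\nu^\gamma$ is the tree-indexed chain with edge law $\gamma$.

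For a function $Y$ of the permutations, put $\Gamma Y=\frac1n\sum_{i,j}(Y^{ij}-Y)^2$. Here $Y^{ij}$ is the value after exchanging the contents of two slots $i,j$ of equal sign. The modified log-Sobolev inequality for random transpositions [GQ, BT] states that $\mathrm{Ent}(e^Y)\le C\,\mathbb E_\gamma[e^Y\Gamma Y]$ for all $Y$. By [BG, Theorem 2.1], this implies
$$\mathbb E_\gamma e^{Y-\mathbb E_\gamma Y}\le\mathbb E_\gamma e^{C_0\Gamma Y}. \tag{2.3}$$
For $Y=s\sqrt n\rho_\sigma(g)$ we have $\Gamma Y\le Cs^2$. Since $\nu^\gamma(g)$ is Lipschitz in $\gamma$, the lemma follows. ∎

**Proposition 2.3.** *If $m_n\to m\in(-1,1)$, then on the simple graph $Z(m_n)/\mathbb EZ(m_n)\to W(\theta_m)$ in law, jointly with the cycle counts.*

*Proof.* We use small subgraph conditioning [Ja, Theorem 1] in the configuration model. It applies to variables $Y_n\ge0$ with two properties:

- Under the law biased by $Y_n$, the joint factorial moments of the cycle counts converge to those of independent Poisson variables with means $\ell_k(1+\delta_k)$.
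- $\mathbb EY_n^2/(\mathbb EY_n)^2\to\exp\sum_k\ell_k\delta_k^2<\infty$.

It then gives $Y_n/\mathbb EY_n\to\prod_k(1+\delta_k)^{N_k}e^{-\ell_k\delta_k}$, jointly with the cycle counts. Afterwards we condition on $N_1=N_2=0$.

*Cycles.* Under $\hat{\mathbb P}_{m_n}$, given $\sigma$, any bounded collection of disjoint pairs of half-edges is present with probability asymptotic to the product of the factors $\gamma_m(s,t)/(dn\,p(s)p(t))$. Here $s,t$ are the signs of a pair and $p$ is the marginal of $\gamma_m$. Summing over the signs around a $k$-cycle gives the trace $1+\theta_m^k$. Overlapping cycles have more edges than vertices and contribute $O(1/n)$. So the first property holds with $\delta_k=\theta_m^k$.

*Second moment.* Write $\gamma=\gamma_{m_n}$, with marginal $p$. Apply (2.1) to $\gamma^{\otimes2}$, with labels $s=(s_1,s_2)$, and sum over all couplings $p'$ of $p$ with itself. Up to polynomial factors, the summand is $\exp(n\max_{\gamma'}\Lambda)$, where
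$$\Lambda=(d-1)\,\mathrm{KL}(p'\|p^{\otimes2})-\tfrac d2\,\mathrm{KL}(\gamma'\|\gamma^{\otimes2})$$
and $\gamma'$ ranges over symmetric laws with marginal $p'$. We claim that the only maximizer of $\Lambda$ is $(p^{\otimes2},\gamma^{\otimes2})$.

First, a maximizer has full support. Indeed, resample each of the two endpoint labels from $p^{\otimes2}$, independently with probability $t$. This preserves the constraints. If $p'$ has zeros, $\Lambda$ increases by at least
$$(d-(d-1))\,p^{\otimes2}(p'=0)\,t\log(1/t)-O(t).$$
If only $\gamma'$ has zeros, it increases by at least $ct\log(1/t)-O(t)$.

So the Lagrange equations hold. With $M(s,t)=e^{\beta(s_1t_1+s_2t_2)}$, they say that $\gamma'(s,t)=y(s)M(s,t)y(t)$ and $y^d=(p')^{d-1}e^{a}$ for some affine function $a(s)$. Since $p'=y\cdot My$, we get $y=(My)^{d-1}e^a$.

Let $K(y)=\log\frac{y_{++}y_{--}}{y_{+-}y_{-+}}$. This is twice the difference between the two effective fields on one coordinate, given the other. Applying the kernel $e^{\beta st}$ to that coordinate maps both fields by the $\theta$-Lipschitz function $\psi$. Doing this for both coordinates gives $|K(My)|\le\theta^2|K(y)|$. Hence $|K(y)|\le\kappa|K(y)|$, so $K(y)=0$. Thus $y$ and $p'$ are products, which proves the claim.

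Now write $p'=p^{\otimes2}(1+zn^{-1/2}\bar s_1\bar s_2)$, where $\bar s_i$ is the standardized spin. Pairing multiplies the variances of $\bar s_1,\bar s_2,\bar s_1\bar s_2$ asymptotically by $1+\theta_m$, $1+\theta_m$, $1+\theta_m^2$. By the local limit theorem, the contribution of $p'$ to $\mathbb EZ^2/(\mathbb EZ)^2$ is asymptotic to the mesh in $z$ times
$$\frac1{\sqrt{2\pi(1+\theta_m^2)}}\exp\Big(-\frac{z^2}2\,\frac{1-(d-1)\theta_m^2}{1+\theta_m^2}\Big).$$
The maximum is unique and nondegenerate, so Laplace's method applies. The ratio tends to $(1-(d-1)\theta_m^2)^{-1/2}=\exp\sum_k\ell_k\theta_m^{2k}$. ∎

From now on we use the unnormalized measure
$$\mu(\sigma)=e^{-n\phi(m_*)}w(\sigma),$$
with Dirichlet form $\mathcal E(u,u')=-\mu[u\mathcal Lu']$ and $\mathcal E(u)=\mathcal E(u,u)$. Put
$$\chi=\chi_{m_*}<0,\qquad X=\sqrt{n/|\chi|}\,(m(\sigma)-m_*),\qquad Z_\pm=\mu(\pm X>0).$$
Let $Z_*$ be $((d-1)\theta_*-1)^{-1/2}$ times the value of $Z(m)/\mathbb EZ(m)$ at an attainable $m$ closest to $m_*$.

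By Proposition 2.3, the ratios $Z/\mathbb EZ$ along two sequences with the same limit differ by $o_P(1)$. Their second moments are bounded, so the difference also tends to zero in $L^1$. Summing over magnetizations with Lemma 2.1 gives, for $\varphi\in C_c(\mathbb R)$,
$$\mu[\varphi(X)]=Z_*\int\varphi(x)\frac{e^{x^2/2}}{\sqrt{2\pi}}\,dx+o_P(1). \tag{2.4}$$
In the same way, jointly with the cycle counts,
$$\big(Z_*,\ e^{-nV(m_\pm)}Z_\pm\big)\ \xrightarrow{\ \mathrm{law}\ }\ \Big(\frac{W(\theta_*)}{\sqrt{(d-1)\theta_*-1}},\ \frac{W(\theta_\pm)}{\sqrt{1-(d-1)\theta_\pm}}\Big). \tag{2.5}$$

## 3. Rigidity of Gibbs measures

Removing an edge $uv$ splits $\mathbb T$ into $\mathbb T_u\ni u$ and $\mathbb T_v\ni v$. Let $\Lambda_\ell$ be the set of vertices of $\mathbb T_v$ at distance less than $\ell$ from $v$. For a field $h'$, define messages
$$x^1_{vu}=h'+\beta\sum_{w\sim v,\,w\ne u}\sigma_w,\qquad x^{\ell+1}=h'+B\psi(x^\ell),\qquad (Bf)_{vu}=\sum_{w\sim v,\,w\ne u}f_{wv}.$$
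Under any Gibbs measure for $h'$, the conditional mean of $\sigma_v$ given the spins outside $\Lambda_\ell$ is $R_\ell=\tanh(\beta\sigma_u+x^\ell_{vu})$. The next lemma uses the coupling argument of [MSW].

**Lemma 3.1.** *Under $\nu_m$, with $h'=h_m$, we have $\mathrm{Var}(R_\ell\mid\sigma_u)\le C\kappa^\ell$. Consequently $x^\ell_{vu}\to x_m$ in $L^2$.*

*Proof.* The variance equals $\mathrm{Cov}(R_\ell,\sigma_v\mid\sigma_u)$. So it is at most the difference between the conditional means of $R_\ell$ given $\sigma_v=+1$ and given $\sigma_v=-1$. In the monotone coupling of these two conditional laws, the expected number of disagreements at depth $\ell$ is $((d-1)\theta_m)^\ell$. Each disagreement changes $R_\ell$ by at most $2\beta\theta^{\ell-1}$.

For the last claim, note that $\nu_m(R_\ell\mid\sigma_u)=\tanh(\beta\sigma_u+x_m)$ and that the messages are bounded. ∎

Call an invariant measure $\rho$ *Ramanujan* if every equivariant family $f=(f_{uv})$ of functions in $L^2(\rho)$ satisfies
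$$\|B^kf-(d-1)^k\rho(f)\|_2\le3dk\,(d-1)^{k/2}\|f\|_2\qquad(k\ge1). \tag{3.1}$$

By Friedman's theorem [Fr], whp all nontrivial adjacency eigenvalues of $G$ have modulus at most $2\sqrt{d-1}+o(1)$. Call a sequence of graphs with this property *near-Ramanujan*.

Along such a sequence, every weak limit of empirical fields is Ramanujan. Indeed, by [LP, Proposition 3.1], the operator $B$ on mean-zero functions of directed edges of $G$ is unitarily equivalent to a direct sum of blocks $\pm1$ and triangular $2\times2$ blocks. The off-diagonal entry of a triangular block has modulus at most $2(d-1)$. Its diagonal entries are the roots of $z^2-az+d-1$ for a nontrivial adjacency eigenvalue $a$, so they have modulus at most $\sqrt{d-1}+o(1)$. This gives (3.1) in the limit for local $f$, and hence for all $f$.

**Lemma 3.2 (rigidity).** *For each compact $I\subset(-1,1)$ there is $\eta>0$ with the following property. Suppose $\rho$ is Ramanujan, is Gibbs for some field $h'$, has magnetization $m\in I$, and satisfies $\mathrm{dist}(\rho,\nu_m)\le\eta$. Then $h'=h_m$.*

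*Proof.* Given the spins at distance at least $\ell$ from an edge $uv$, the law of $(\sigma_u,\sigma_v)$ is proportional to $\exp(\beta st+x^\ell_{uv}s+x^\ell_{vu}t)$. These conditional laws form a backward martingale. On bounded sets they are bi-Lipschitz functions of the two messages. Hence $x^\ell$ converges a.s. to an equivariant family $x$ with
$$x=h'+B\psi(x),\qquad \mathrm{Var}_\rho(x)\le C\,\mathrm{Var}_\rho(x^\ell).$$

The field $h'$ is a continuous function of the law of a star, and $x^\ell$ is local. So Lemma 3.1 and the compactness of $I$ show that $\mathrm{Var}_\rho(x)$ is arbitrarily small when $\eta$ is small. We show that this variance is either zero or bounded below.

Let $\bar x=\rho(x)$ and $y=x-\bar x$, so $|y|\le2d\beta$. Since $\kappa<1$, we can fix $k$ with $3dk\kappa^{k/2}\le1/8$. By the Riesz–Thorin theorem, there is then $p\in(2,4)$, independent of $\rho$, such that
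$$\theta^k\|B^kf-(d-1)^k\rho(f)\|_p\le\tfrac14\|f\|_p .$$

Put $c_0=\bar x$ and $c_{j+1}=h'+(d-1)\psi(c_j)$. Then $|x-c_{j+1}|\le\theta B|x-c_j|$, so $|x-c_k|\le\theta^kB^k|y|$. Therefore
$$\|y\|_p\le2\|x-c_k\|_p\le2((d-1)\theta)^k\|y\|_1+\tfrac12\|y\|_p,$$
which gives $\|y\|_p\le C\|y\|_2$.

By Taylor's formula, $(1-\psi'(\bar x)B)y$ is a mean-zero function of norm at most $C\|y^2\|_2$. By (3.1), the operator $1-\psi'(\bar x)B$ has a uniformly bounded inverse on mean-zero functions. Hence
$$\|y\|_2\le C\|y^2\|_2\le C'\|y\|_p^{p/2}\le C''\|y\|_2^{p/2}.$$
As $p>2$, a small $y$ must vanish. The edge law of $\rho$ is then proportional to $e^{\beta st+\bar x(s+t)}$. So $\bar x=x_m$ and $h'=h_m$. ∎

**Proof of Proposition 2.** We use Shriver's observation [Sh] that, beyond the reconstruction threshold, $\nu_0$ cannot be approximated on a random regular graph. For $f_{uv}=\sigma_u$ we have $\nu_0(f\,B^kf)=((d-1)\theta)^k$, which violates (3.1) when $\kappa>1$. So there is $\eta>0$ such that whp every $\sigma$ has $\mathrm{dist}(\rho_\sigma,\nu_0)>\eta$.

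Lemmas 2.1 and 2.2 now give $\mu(|m|\le2/n)\le e^{-2cn}$ whp, for some $c>0$. The Bethe formula for the free energy [DM] says that $\frac1n\log\sum_\sigma w(\sigma)\to\phi(m_-)$. By symmetry, $Z_-=e^{n(\Delta+o_P(1))}$. Apply (1.2) to the chain started from $\mu(\cdot\mid m<0)$. By monotonicity, the chain started from $\ominus$ reaches $\{m\ge b\}$ no sooner. ∎

## 4. The linearized dynamics at the saddle

This section takes place on $\mathbb T$, under $\nu$.

### 4.1 Observables

For a finite subtree $T$ with $|T|\ge2$ vertices, let $H_T$ be the space of functions $f(\sigma_T)$ with $\nu(f\mid\sigma_{T\setminus v})=0$ for every leaf $v$ of $T$.

If a subtree $T'$ does not contain $T$, then for some leaf $v$ of $T$ it lies in the component of $\mathbb T\setminus v$ that contains $T\setminus v$. By the Markov property, $H_T$ is then orthogonal to every function of $\sigma_{T'}$. In particular, the spaces $H_T$ are mutually orthogonal and orthogonal to affine functions of the spins.

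By induction on the supporting subtree, every centred local function has a unique finite decomposition
$$g=\sum_va_v(g)(\sigma_v-m_*)+\sum_Tg_T,\qquad g_T\in H_T .$$

An *observable* is a formal sum $F=a\sum_v(\sigma_v-m_*)+\sum_TF_T$, where the family $F_T\in H_T$ is equivariant and vanishes for large $|T|$. Its *size* is the largest $|T|$ that occurs. Up to constants, observables are exactly the formal sums in (1.1).

Let $\mathcal O$ be the space of observables, with inner product
$$(F,F')=|\chi|\,aa'+\sum_{T\ni o}\frac{\nu(F_TF_T')}{|T|}.$$
Let $e=|\chi|^{-1/2}\sum_v(\sigma_v-m_*)$, which is a unit vector. Put
$$JF=F-2(F,e)e,\qquad [F,F']=(F,JF').$$
The form $[\cdot,\cdot]$ has one negative direction. It plays the role of the covariance at the saddle.

Given a centred local $g$, average it over the stabilizer of $o$ and sum the translates. This produces an observable $\Pi g$, with linear coefficient $\sum_va_v(g)$. The mass transport principle gives
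$$\sum_{T\ni o}\frac{\nu(F_T(\Pi g)_T)}{|T|}=\sum_T\nu(F_Tg)\qquad(F\in\mathcal O). \tag{4.1}$$
In particular, $\Pi g$ is unchanged when $g$ is moved by an automorphism. Mass transport also shows that, for any invariant $\rho$, the number $\rho(g)$ depends only on $F=\Pi g$. It equals $a\rho(\sigma_o-m_*)+\sum_{T\ni o}\rho(F_T)/|T|$.

A *divergence* is a symmetric local function $D$ with $Q_oD=0$.

**Lemma 4.1.** *For $F\in\mathcal O$ and a divergence $D$, we have $[F,\Pi D]=\nu(D\,\partial_oF)$. In particular, $[F,\mathcal LF']=-\mathcal D(F,F')$.*

*Proof.* Let $c_v=\nu(\sigma_vD)$, which vanishes for $v\ne o$. We also have
$$c_v=(1-m_*^2)\sum_u\theta_*^{\,\mathrm{d}(u,v)}a_u(D),$$
where $\mathrm d$ is the graph distance. A direct computation gives
$$(1+(d-1)\theta_*^2)\,c_v-\theta_*\sum_{u\sim v}c_u=(1-m_*^2)(1-\theta_*^2)\,a_v(D).$$
Summing over $v$ yields $c_o=\chi\sum_va_v(D)$. By (4.1),
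$$[F,\Pi D]=a\,\nu(\sigma_oD)+\sum_T\nu(F_TD)=\nu(D\,\partial_oF).$$
For the second claim, take $D=r_o\partial_oF'$, for which $\Pi D=-\mathcal LF'$. ∎

### 4.2 Every observable is almost a divergence

Let $\mathcal O_3$ consist of the observables having only components with $|T|\ge3$. On $\mathcal O_3$ define the stronger norm $\|f\|_+^2=\sum_{T\ni o}\nu(f_T^2)$.

**Lemma 4.2.** *For every $F\in\mathcal O$ and $\varepsilon>0$, there is a divergence $D$ with $\Pi D=F+f$, where $f\in\mathcal O_3$ and $\|f\|_+\le\varepsilon$.*

*Proof.* Let $\mathcal R$ be the linear space of all $\Pi D$. It contains $\Pi(g-\nu(g\mid\sigma_{\Lambda^c}))$ for every local $g$ and finite $\Lambda$. Indeed, inverting the heat-bath generator in $\Lambda$ writes this difference as $\sum_{v\in\Lambda}\partial_v\tilde g$ with $\tilde g$ local.

*Step 1: reduction to $\mathcal O_3$.* The projection of $\mathcal R$ to the observables of size at most $2$ is onto. Otherwise, some nonzero $F'$ of size at most $2$ satisfies $[F',\mathcal R]=0$, and Lemma 4.1 gives $\partial_oF'=0$. But $F'=a'\sum_v\sigma_v+a''\sum_{uv}\sigma_u\sigma_v$ up to a constant. So $\partial_oF'=(a'+a''S_o)\partial_o\sigma_o$, which forces $F'=0$. It therefore suffices to treat $F\in\mathcal O_3$.

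*Step 2: a contraction.* Let $L(T)$ be the number of leaves of $T$, and put
$$N(f)^2=\sum_{T\ni o}\frac{\nu(f_T^2)}{|T|\,L(T)}.$$
We claim that, for a suitable $\ell$, every $f\in\mathcal O_3$ is congruent modulo $\mathcal R$ to some $f'\in\mathcal O_3$ with
$$N(f')\le\tfrac12N(f),\qquad \mathrm{size}(f')\le\mathrm{size}(f)+d^{\ell+1}. \tag{4.2}$$

Fix a directed edge $(u,v)$. Let $\mathcal T_j$ be the set of subtrees $T\ni u,v$ with $|T|\ge3$ such that $T\cap\mathbb T_v$ lies within distance $j$ of $v$. Let $n_j(T)$ be the number of directed edges of $T$ that have this property. For invariant weights $t(T)\ge0$, mass transport gives
$$d\sum_{T\in\mathcal T_j}t(T)=\sum_{T\ni o,\ |T|\ge3}\frac{n_j(T)\,t(T)}{|T|}. \tag{4.3}$$
Here $n_0(T)=L(T)$. Moreover $n_j(T)\le2(j+1)L(T)$. To see this, note that each edge counted by $n_j$ disappears within $j+1$ rounds of deleting all leaves, and each round deletes at most $L(T)$ edges.

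Put $g=d\sum_{T\in\mathcal T_0}f_T/L(T)$. By (4.1) and (4.3), $\Pi g=f$ and $\nu(g^2)=d\,N(f)^2$. Let
$$g'=\nu(g\mid\sigma_{\Lambda_\ell^c}),\qquad f'=\Pi g' .$$
Then $f-f'\in\mathcal R$. The size bound in (4.2) holds because conditioning enlarges the support of each $f_T$ only by $\Lambda_\ell$ and its boundary.

Since $v$ is a leaf of every $T\in\mathcal T_0$, we can write $g=q\cdot(\sigma_v-\nu(\sigma_v\mid\sigma_u))$, where $q$ depends only on the spins in $\mathbb T_u$. Hence $g'=q\cdot(R_\ell-\nu(R_\ell\mid\sigma_u))$. Lemma 3.1 gives
$$\nu(g'^2)\le C\kappa^\ell N(f)^2 .$$

The function $g'$ is orthogonal to all functions of the spins in $\mathbb T_u$. It is also orthogonal to all functions of the spins in $\mathbb T_v\cup\{u\}$, because $g$ is, and conditioning on $\sigma_{\Lambda_\ell^c}$ preserves that class. So $g'$ has no affine part, and $g'_T=0$ unless $T\in\mathcal T_\ell$. In particular $f'\in\mathcal O_3$.

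Apply (4.1) with $F_T=f'_T/L(T)$, then Cauchy–Schwarz and (4.3):
$$N(f')^2=\sum_{T\in\mathcal T_\ell}\nu(F_Tg')\le\nu(g'^2)^{1/2}\Big(\frac{2(\ell+1)}d\Big)^{1/2}N(f').$$
Thus $N(f')^2\le C(\ell+1)\kappa^\ell N(f)^2$. This proves (4.2) for large $\ell$.

*Step 3: iteration.* After $j$ steps the remainder has size $O(j)$ and $N$-norm $O(2^{-j})$. Since $\|f\|_+\le\mathrm{size}(f)\,N(f)$, its $\|\cdot\|_+$-norm tends to zero. ∎

### 4.3 The unstable direction

**Proposition 4.3.** *We have $0<\lambda<\infty$. There is a bounded sequence $F_j\in\mathcal O$ with*
$$[F_j,F_j]=-1,\qquad (F_j,e)>0,\qquad \mathcal D(F_j,F_j)\to\lambda,\qquad \|\mathcal LF_j-\lambda F_j\|\to0 .$$

*Proof.* Let $\mathcal H$ be the completion of $\mathcal O$, and let $A=-J\mathcal L$ on $\mathcal O$. By Lemma 4.1, $(F,AF')=\mathcal D(F,F')$. So $A$ is symmetric and nonnegative.

If $F$ has size at most $k$, orthogonality gives
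$$\mathcal D(F,F)\le C\Big(a^2+\sum_{T\ni o}\nu(F_T^2)\Big)\le C'k\|F\|^2 .$$
Also, $AF$ has size at most $k+d$. Hence $\|AF\|\le C'(k+d)\|F\|$, and so $\|A^jF\|\le C_F^{\,j}\,j!$ for $j\ge1$. By Nelson's analytic vector theorem [RS, Theorem X.39], $A$ is essentially self-adjoint. We keep the letter $A$ for its closure.

This closure is injective. If $AF=0$, choose $F_j\in\mathcal O$ with $F_j\to F$ and $AF_j\to0$. Then $\mathcal D(F_j,F_j)\to0$, so Lemma 4.1 gives $[F,\Pi D]=0$ for every divergence $D$. Lemma 4.2 then gives $F=0$.

By the spectral theorem, $t\mapsto t\,(e,(A+t)^{-1}e)$ therefore increases continuously from $0$ to $1$ on $(0,\infty)$. Let $\lambda'$ be the point where it equals $1/2$, and put $F_*=(A+\lambda')^{-1}e$. Then
$$AF_*=e-\lambda'F_*=-\lambda'JF_*,\qquad [F_*,F_*]=-(F_*,AF_*)/\lambda'<0,\qquad (F_*,e)>0 .$$
Approximate $F_*$ by elements of $\mathcal O$ in the graph norm, and normalize. This gives the required sequence with $\lambda'$ in place of $\lambda$. It also shows that $\lambda\ge\lambda'$.

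For the converse, note that $(e,A(A+\lambda')^{-1}e)=1/2$. By Cauchy–Schwarz, $2(AF,e)^2\le(F,A(A+\lambda')F)$ for $F\in\mathcal O$. Hence
$$\mathcal D(F,\mathcal LF)=2(AF,e)^2-\|AF\|^2\le\lambda'\,\mathcal D(F,F).$$
So $\lambda=\lambda'$. ∎

## 5. The saddle window on the graph

For $F=\Pi g$, define the fluctuation field $Y_F(\sigma)=\sqrt n\,\rho_\sigma(g)$. Thus $Y_e=X$. A single spin flip changes $Y_F$ by $O(n^{-1/2})$.

**Lemma 5.1.**

*(a) For all $F\in\mathcal O$ and $K,p\ge0$, $\ \mathbb E\mu[|Y_F|^p;|X|\le K]=O(1)$.*

*(b) For $f\in\mathcal O_3$, $\ \limsup_n\mathbb E\mu[Y_f^2;|X|\le K]\le C_K\|f\|_+^2$, with $C_K$ independent of $f$.*

*(c) If $f\in\mathcal O_3$ and $\|f\|_+$ is small enough, there is $\varepsilon>0$ such that*
$$\mathbb E\mu\big[|Y_f|;\ |Y_f|\ge X/2,\ 1\le X\le\varepsilon\sqrt n\big]=O(1).$$

*Proof.* Consider a slice $\{X=x\}$ with magnetization $m$, where $|x|\le\varepsilon\sqrt n$ and $\varepsilon$ is small. By Lemmas 2.1 and 2.2,
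$$\mathbb E\mu(X=x)\le Cn^{-1/2}e^{2x^2/3},\qquad \hat{\mathbb E}_m|Y_F|^p\le C(1+|x|)^p. \tag{5.1}$$
This gives (a).

For (b) and (c), use the notation of the proof of Lemma 2.2, and put $z=\sqrt n|\gamma-\gamma_{m_*}|$. We claim that, for $|s|\le\sqrt n$,
$$\log\mathbb E_\gamma e^{sY_f}\le C_1s^2\|f\|_+^2+C_f\,n^{-1/2}(1+|s|+z)^3, \tag{5.2}$$
where $C_1$ does not depend on $f$.

First consider the mean. Each $f_T$ is a function of the interior spins of $T$, times the product over its leaves $v$ of $\sigma_v-\nu(\sigma_v\mid\text{the neighbour of }v\text{ in }T)$. There are at least two leaves, so $\nu^\gamma(f_T)=O(z^2/n)$. By (2.2), $|\mathbb E_\gamma Y_f|\le C_f(1+z^2)/\sqrt n$.

Next consider $\Gamma Y_f$. For an edge $uv$, let $\Psi=\sum_{T\ni u,v}f_T$. By orthogonality, $\nu(\Psi^2)\le\|f\|_+^2$. Outside an expected fraction $O(1/n)$ of the pairs $i,j$, the edges at the slots $i,j$ have disjoint tree neighbourhoods. In that case $\sqrt n(Y_f^{ij}-Y_f)$ is the sum of $\Psi$ at these two edges after the exchange, minus the same sum before it. The exchange preserves the law of the permutations, so (2.2) gives
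$$\mathbb E_\gamma\Gamma Y_f\le C\nu^\gamma(\Psi^2)+C_f/n\le C\|f\|_+^2+C_f(1+z)/\sqrt n .$$

One exchange alters $O(n)$ terms of $\Gamma Y_f$, each of size $O(n^{-2})$. Hence $\Gamma(\Gamma Y_f)\le C_f/n$. Applying (2.3) twice,
$$\log\mathbb E_\gamma e^{s(Y_f-\mathbb E_\gamma Y_f)}\le C_0s^2\,\mathbb E_\gamma\Gamma Y_f+C_fs^4/n .$$
This proves (5.2).

For (b), take $s=\pm1/\|f\|_+$ on the event $\{z\le n^{1/10}\}$. The complement has superpolynomially small probability, and $|Y_f|\le C_f\sqrt n$ always.

For (c), let $1\le x\le\varepsilon\sqrt n$. Choose $C_2$ with $\hat{\mathbb P}_m(z>C_2x)\le Ce^{-2x^2}$. On $\{z\le C_2x\}$, take $s=\pm8x$ in (5.2). The conditional probability of $\{|Y_f|\ge x/2\}$ is then at most
$$2\exp\big(-x^2(4-64C_1\|f\|_+^2-C_f'\varepsilon)\big).$$
This is at most $2e^{-2x^2}$ if first $\|f\|_+$ and then $\varepsilon$ are small. By Cauchy–Schwarz and (5.1), the slice contributes at most $Cn^{-1/2}xe^{-x^2/3}$. These contributions have a bounded sum. ∎

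Let $\mathbb M$ be the infinite measure under which $X$ has density $e^{x^2/2}/\sqrt{2\pi}$ and, given $X$, the variables $(Y_f)_{f\perp e}$ are centred Gaussian with covariance $(f,f')$. Extend linearly by $Y_{\alpha e+f}=\alpha X+Y_f$.

**Proposition 5.2.** *Let $\varphi$ be a function of $X$ and finitely many fields $Y_F$. Suppose it is $\mathbb M$-a.e. continuous, grows at most polynomially, and vanishes for large $|X|$. Then $\mu[\varphi]=Z_*\mathbb M[\varphi]+o_P(1)$.*

*Proof.* Let $F_0=e,F_1,\dots,F_k$ be orthonormal. Suppose first that $\varphi$ is a smooth compactly supported function of $(Y_{F_0},\dots,Y_{F_k})$, with partial derivatives $\varphi_i$.

For a divergence $D$, we have $Q_vD_v=0$ at good vertices. By Taylor's formula, Lemma 5.1(a) and Lemma 4.1, the following identities hold up to $o_P(1)$:
$$\mu[Y_{\Pi D}\,\varphi]=\frac1{\sqrt n}\sum_v\mu[D_v\,\partial_v\varphi]=\sum_i\mu[\varphi_i\,\rho_\sigma(D\,\partial_oF_i)]=\sum_i[F_i,\Pi D]\,\mu[\varphi_i].$$
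Approximate $F_j$ by $\Pi D$ using Lemma 4.2, and control the error by Lemma 5.1(b). This gives
$$\mu[Y_{F_j}\varphi]=[F_j,F_j]\,\mu[\varphi_j]+o_P(1).$$

The images of $\mu$ under $(Y_{F_0},\dots,Y_{F_k})$ form a tight sequence of random Radon measures. By the last display, any limit in law, multiplied by $e^{(-y_0^2+y_1^2+\dots+y_k^2)/2}$, has zero distributional gradient. So the limit is a multiple of $\mathbb M$, and (2.4) identifies the multiple with the joint limit of $Z_*$. Lemma 5.1(a) extends the conclusion to functions of polynomial growth. ∎

**Proposition 5.3.** *There is a constant $C$ with the following property. For each $\varepsilon>0$ there are $K$ and a function $g$ with values in $[0,1]$, equal to $1_{X>0}$ on $\{|X|\ge K+1\}$, such that, up to errors $o_P(1)$,*
$$\mu[(\mathcal Lg)^2]\le\varepsilon^2Z_*,\qquad \mu[(g-1_{X>0})^2]\le CZ_*,\qquad \Big|\mathcal E(g)-\frac{\lambda Z_*}{2\pi}\Big|\le\varepsilon Z_* .$$

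*Proof.* Take $F=F_j$ from Proposition 4.3. Put $Y=Y_F$ and $\alpha=(F,e)\ge1$; the values of $\alpha$ are bounded in $j$. Let $\Phi$ be the standard normal distribution function. Let $\zeta$ be a smooth cutoff, equal to $1$ on $[-K,K]$ and to $0$ outside $[-K-1,K+1]$, with derivatives bounded uniformly in $K$. Define
$$g=1_{X>0}+\zeta(X)\big(\Phi(Y)-1_{X>0}\big).$$
This is a smooth function of $(X,Y)$.

At good vertices the graph dynamics acts on fields as the tree dynamics does. So $\mathcal LY_F=Y_{\mathcal LF}+O_P(n^{-1/2})$ uniformly in $\sigma$, and likewise for $X$. Taylor's formula and Lemma 5.1(a) give
$$\mathcal Lg=g_xY_{\mathcal Le}+g_yY_{\mathcal LF}+\mathcal D(e,e)g_{xx}+2\mathcal D(e,F)g_{xy}+\mathcal D(F,F)g_{yy},$$
with an error that is $o_P(1)$ in $L^2(\mu)$. Similarly,
$$\mathcal E(g)=\mu\big[\mathcal D(e,e)g_x^2+2\mathcal D(e,F)g_xg_y+\mathcal D(F,F)g_y^2\big]+o_P(1).$$
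By Proposition 5.2, it remains to compute the corresponding $\mathbb M$-integrals.

Write $F=\alpha e+\sqrt{\alpha^2-1}\,e_1$ with a unit vector $e_1\perp e$, and put $Y'=\sqrt{\alpha^2-1}\,X+\alpha Y_{e_1}$. The map $(X,Y_{e_1})\mapsto(Y,Y')$ is a hyperbolic rotation. So $(Y,Y')$ has $\mathbb M$-density $e^{(y^2-y'^2)/2}/2\pi$.

It follows that $2\pi\,\Phi'(Y)^2\,\mathbb M$ is a centred Gaussian probability measure, under which each $Y_{F'}$ has variance at most $C\|F'\|^2$. Moreover, on $\{XY\le0\}$ we have $Y^2\le(1-\alpha^{-2})Y'^2$. Put $\omega=e^{-Y^2/2}+1_{XY\le0}$. Then $\mathbb M[\omega^2]\le C$, and $\omega^2$ times any polynomial in the fields is $\mathbb M$-integrable.

The second estimate now follows from $|g-1_{X>0}|\le\omega$. The first and second derivatives of $g$ are bounded by $C(1+|Y|)\omega$. So the region $\{|X|>K\}$ contributes arbitrarily little to the other two integrals when $K$ is large.

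On $\{|X|\le K\}$, the expression for $\mathcal Lg$ equals $\Phi'(Y)Y_{F'}$, where $F'=\mathcal LF-\mathcal D(F,F)F$. Its square has integral at most $C\|F'\|^2$. The integrand for $\mathcal E(g)$ is $\mathcal D(F,F)\Phi'(Y)^2$, whose integral over the whole space is $\mathcal D(F,F)/2\pi$. Choose $j$ large and then $K$ large. ∎

## 6. The wells

We couple all initial states in the usual monotone way. Each vertex has a plus clock and a minus clock, both of rate $\bar c=\max c_\pm$, with uniform marks in $[0,\bar c]$. When the $\pm$ clock rings, the spin is set to $\pm1$ if the mark is at most $c_\pm(S_v)$. Write $\xi^\sigma$ for the copy started at $\sigma$.

Let $\Delta_0=\min(V(m_-),V(m_+))$ and $t_0=e^{n\Delta_0/2}$. Define
$$\mathcal W_+=\Big\{\sigma:\ \mathbf P\big(\xi^\sigma_{t_0}=\xi^\oplus_{t_0}\text{ and }m(\xi^\sigma_t)>m_*\text{ for all }t\le t_0\big)\ge1-\tfrac1n\Big\}.$$
This is an increasing subset of $\{X>0\}$. Define $\mathcal W_-$ symmetrically. The next proof compares the extremal initial state with the phase, as in [GS].

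**Lemma 6.1.** *There is $c_1>0$ such that whp $\mu(\{\pm X>0\}\setminus\mathcal W_\pm)\le e^{n(V(m_\pm)-c_1)}$.*

*Proof.* We treat the plus sign. On $\mathbb T$, the dynamics started from $\oplus$ converges to the maximal Gibbs measure $\nu_{m_+}$, which is stationary [Li, Chapters III and IV]. Given $\varepsilon>0$, fix $t$ such that $\mathbf E\xi^\oplus_t(o)\le m_++\varepsilon$ on $\mathbb T$.

By finite speed of propagation, there is a symmetric local $g$ such that $|\mathbf E\xi^\sigma_t(v)-g_v(\sigma)|\le\varepsilon$ for all $\sigma$, both on $\mathbb T$ and at good vertices of $G$. Thus $g(\oplus)\le m_++2\varepsilon$ and $\nu_{m_+}(g)\ge m_+-\varepsilon$.

Call $\sigma$ *nice* if $\rho_\sigma(g)\ge m_+-2\varepsilon$. The function $V$ has a unique maximum on $[m_*,1)$, at $m_+$. By Lemmas 2.1 and 2.2, whp the configurations in $\{X>0\}$ that are not nice have total mass at most $e^{n(V(m_+)-c)}$, for some $c>0$.

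If $\sigma$ is nice, then $\mathbf E[m(\xi_t^\oplus)-m(\xi_t^\sigma)]\le7\varepsilon$. So with probability at least $1/2$, the two copies disagree at $j\le7\varepsilon n$ sites. The next $j$ rings force exactly these sites to $+1$ with probability at least $j!(c'/n)^j$. They occur within unit time with probability at least $1/2$. Fix $\varepsilon$ so small that the two copies coalesce by time $t+1$ with probability at least $e^{-n\Delta_0/4}$.

Now start the chain from $\mu$ restricted to $\{X>0\}$, and inspect it at the multiples of $t+1$ up to $t_0-t-1$. The event in the definition of $\mathcal W_+$ can fail in three ways.

- The trajectory leaves $\{X>0\}$ by time $t_0$. Apply (1.2) to the slice just outside this set: such trajectories have mass $O_P(nt_0)$.
- The trajectory lies in $\{X>0\}$ but is not nice at more than half of the inspections. By stationarity and Markov's inequality, these have mass at most $2e^{n(V(m_+)-c)}$.
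- The trajectory is nice at half of the inspections or more, but does not coalesce with $\xi^\oplus$. At each nice inspection, coalescence follows with conditional probability at least $e^{-n\Delta_0/4}$, by monotonicity. So this has superexponentially small probability.

Markov's inequality in the initial state finishes the proof. ∎

## 7. Escape from the saddle

Let $p_+(\sigma)$ be the probability that the chain from $\sigma$ *fails* to reach $\mathcal W_+\cap\{m\ge b\}$ by time $t_0$ while staying in $\{X>0\}$. Let $p_-(\sigma)$ be the probability that it fails to reach $\mathcal W_-$ by time $t_0$ while staying in $\{X<0\}$.

**Proposition 7.1.** $\mu[p_\pm^2;\ 0<\pm X\le n^{1/4}]=O_P(1)$.

Our assumptions are invariant under reversing all spins and the field, so it suffices to treat $p_+$. Increasing $b$ only strengthens the claim. We may therefore assume that $V(b)>V(m_+)-c_1/2$.

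### 7.1 A flattened chain

Take $\eta$ from Lemma 3.2 with $I=[m_*,m_+]$, and let
$$\mathcal B=\{\sigma:\ m_*\le m(\sigma)\le b,\ \mathrm{dist}(\rho_\sigma,\nu_{m(\sigma)})>\eta\}.$$
By Lemma 2.2, $\hat{\mathbb P}_m(\mathcal B)\le Ce^{-c_2n}$ for some $c_2>0$. Fix $0<\delta<\min(c_1/6,\,c_2,\,\Delta_0/4)$.

Choose a smooth nondecreasing function $U$ on $[-1,1]$ that vanishes on a neighbourhood of $[-1,m_*]$ and satisfies
$$U'<V'\ \text{ on }(m_*,b],\qquad V-U\le\delta\ \text{ on }[m_*,b].$$
This is possible because $V'>0$ on $(m_*,b]$. Put $\tilde\mu=e^{-nU(m)}\mu$. By Lemma 2.1,
$$\tilde\mu(m_*\le m\le b)=O_P(ne^{\delta n}),\qquad \tilde\mu(\mathcal B)=o_P(1). \tag{7.1}$$

The *flattened chain* uses the same clocks as $\xi$, but accepts an upward flip from magnetization $m$ only with probability $e^{-n(U(m+2/n)-U(m))}$. It is reversible for $\tilde\mu$, and its flip rates are bounded above and below. Started from the same state, it stays below $\xi$.

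Write $\tilde{\mathcal E}$ and $\tilde Q_v$ for its Dirichlet form and conditional expectations. In this section, $\|\cdot\|$ is the norm of $L^2(\tilde\mu)$.

**Lemma 7.2 (Hardy inequality).** *Whp, uniformly over functions $u$ with values in $[0,1]$ that vanish on $\{m\ge b\}$,*
$$\tilde\mu[u^2;X>0]\le C\tilde{\mathcal E}(u)+O_P(1).$$

*Proof.* For uniformly bounded functions $D_v$, write $D_v=\tilde Q_vD_v+(1-\tilde Q_v)D_v$. Move $1-\tilde Q_v$ onto $u^2$ and apply Cauchy–Schwarz. This gives
$$\Big|\sum_v\tilde\mu[D_vu^2]\Big|\le C\sqrt n\,\tilde{\mathcal E}(u)^{1/2}\|u\|+\|u\|^2\sum_v\|\tilde Q_vD_v\|_\infty . \tag{7.2}$$

*Step 1: near the saddle.* By Lemma 4.2, choose a divergence $D$ with $\Pi D=e+f$ such that Lemma 5.1(c) applies to $f$. Take $\varepsilon$ as in that lemma, and small enough that $U=0$ when $X\le2\varepsilon\sqrt n$.

Suppose $u$ is supported in $\{1\le X\le\varepsilon\sqrt n\}$. On this set,
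$$\frac1{\sqrt n}\sum_vD_v=X+Y_f\ge\tfrac12-|Y_f|\,1_{|Y_f|\ge X/2}.$$
Apply (7.2) for the original chain, which agrees with the flattened one here. Since $Q_vD_v=0$ at good vertices, Lemma 5.1(c) gives
$$\tfrac12\|u\|^2\le C\tilde{\mathcal E}(u)^{1/2}\|u\|+o_P(1)\|u\|^2+O_P(1).$$
Hence $\|u\|^2\le C\tilde{\mathcal E}(u)+O_P(1)$.

*Step 2: away from the saddle.* We claim that whp every $u$ with values in $[0,1]$, supported in $\{X\ge\varepsilon\sqrt n/2,\ m\le b\}$, satisfies $\|u\|^2\le\tilde{\mathcal E}(u)+1$.

Suppose not. Along a subsequence, we can then choose deterministic graphs, each carrying a counterexample $u$, with three further properties. They are near-Ramanujan, all but $o(n)$ vertices are good for each fixed radius, and $\tilde\mu(\mathcal B)\to0$. Let $\mathsf P$ be the probability measure $u^2\tilde\mu/\|u\|^2$. Since $\|u\|\ge1$, we have $\mathsf P(\mathcal B)\to0$.

For a symmetric local $g$ that does not depend on $\sigma_o$, put
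$$D_v=g_v\cdot\Big(\sigma_v-\tanh\big(\beta S_v+h-U'(m(\sigma))\big)\Big),\qquad \Theta_g=\frac1n\sum_vD_v .$$
At good vertices, $\|\tilde Q_v(\Theta_gD_v)\|_\infty=O(1/n)$. Apply (7.2) to the functions $\Theta_gD_v$, and use $\tilde{\mathcal E}(u)\le\|u\|^2$. This shows that $\Theta_g\to0$ in $L^2(\mathsf P)$.

By a diagonal argument, there are configurations $\sigma_n\notin\mathcal B$ in the support of $u$ with $\Theta_g(\sigma_n)\to0$ for every $g$. Let $\rho$ be a limit point of $\rho_{\sigma_n}$. It is Ramanujan, its magnetization $m$ lies in $(m_*,b]$, and $\mathrm{dist}(\rho,\nu_m)\le\eta$.

The vanishing of all the $\Theta_g$ gives the single-site DLR equations for the field $h-U'(m)$. So $\rho$ is Gibbs for that field. Lemma 3.2 yields $h-U'(m)=h_m$, that is, $U'(m)=V'(m)$. This contradicts the choice of $U$.

*Step 3: patching.* For general $u$, put
$$u_1=u\,\zeta_0(X)\,\zeta_1(X/\sqrt n),\qquad u_2=u\,\big(1-\zeta_1(X/\sqrt n)\big).$$
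Here $\zeta_0$ rises linearly from $0$ to $1$ on $[1,2]$, and $\zeta_1$ falls linearly from $1$ to $0$ on $[\varepsilon/2,\varepsilon]$. Let $I_u=\tilde\mu[u^2;X>0]$. Since $\mu(|X|\le3)=O_P(1)$,
$$I_u\le2\|u_1\|^2+2\|u_2\|^2+O_P(1),\qquad \tilde{\mathcal E}(u_i)\le C\tilde{\mathcal E}(u)+CI_u/n+O_P(1).$$
Apply Steps 1 and 2, and absorb the term $CI_u/n$. ∎

### 7.2 Proof of Proposition 7.1

Let $t_1=e^{2\delta n}\le t_0$. Let $\tilde\tau$ be the time at which the flattened chain reaches $\{m\ge b\}$, with $\tilde\tau=\infty$ if it visits $\{X\le0\}$ first. Put $u(\sigma)=1-\tilde{\mathbf E}_\sigma e^{-\tilde\tau/t_1}$.

Among functions equal to $1$ on $\{X\le0\}$ and to $0$ on $\{m\ge b\}$, this $u$ minimizes
$$\tilde{\mathcal E}(u)+t_1^{-1}\,\tilde\mu[(1-u)^2;\ m_*<m<b].$$
Compare it with the function of $X$ that falls linearly from $1$ to $0$ on $[0,1]$. By (7.1), $\tilde{\mathcal E}(u)=O_P(1)$. Lemma 7.2 then gives $\tilde\mu[u^2;X>0]=O_P(1)$. Note also that $\tilde{\mathbf P}_\sigma(\tilde\tau>t_1)\le2u(\sigma)$.

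Let $\mathcal A$ be the part of the lowest slice of $\{m\ge b\}$ that lies outside $\mathcal W_+$. By Lemma 6.1 and $U(b)\ge V(b)-\delta$, whp $\tilde\mu(\mathcal A)\le e^{n(\delta-c_1/2)}$. Let $q(\sigma)$ be the probability that the flattened chain visits $\mathcal A$ by time $t_1$. By (1.2) and $3\delta<c_1/2$, we have $\tilde\mu[q]=o_P(1)$.

The sets $\mathcal W_+\cap\{m\ge b\}$ and $\{X>0\}$ are increasing, and $\xi$ dominates the flattened chain. Hence $p_+\le2u+q$ on $\{m_*<m<b\}$. Finally, $\tilde\mu=\mu$ on $\{X\le n^{1/4}\}$ for large $n$. ∎

## 8. Proof of Theorem 1

Put
$$\mathsf c_n=\frac{\lambda Z_*}{2\pi},\qquad T_n=\frac{Z_-}{\mathsf c_n}.$$
By (2.5), $e^{-n\Delta}T_n$ has the limit stated in (i). Both $\mathsf c_n$ and $1/\mathsf c_n$ are tight, and $t_0/T_n\to0$ in probability.

### 8.1 The flux through the saddle

Suppose a function $u$ and numbers $u_\pm$, all with values in $[0,1]$, satisfy
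$$|u-u_\pm|\le p_\pm+o_P(1)\quad\text{uniformly on }\{\pm X>0\}. \tag{8.1}$$
Take $g$ from Proposition 5.3, and put $\bar u=u_-+(u_+-u_-)g$. Then
$$\mathcal E(u,g)=(u_+-u_-)\,\mathcal E(g)-\mu[(u-\bar u)\,\mathcal Lg].$$

The function $\mathcal Lg$ vanishes outside $\{|X|\le K+2\}$. By Propositions 7.1 and 5.3, the $L^2(\mu)$-norm of $u-\bar u$ on this set is at most $M_n+o_P(1)$. Here $M_n$ is a tight sequence that does not depend on $\varepsilon$ or $K$. The slice $\{X=0\}$ is negligible, since its mass is $o_P(1)$. By Cauchy–Schwarz,
$$|\mathcal E(u,g)-(u_+-u_-)\,\mathsf c_n|\le\varepsilon M_n'+o_P(1), \tag{8.2}$$
where $M_n'$ is tight and independent of $\varepsilon$.

### 8.2 Parts (i) and (ii)

Let $A$ be any set with $\mathcal W_+\cap\{m\ge b\}\subset A\subset\{m\ge b\}$. Fix $z>0$, put $s=z/T_n$, and let $u(\sigma)=\mathbf E_\sigma e^{-s\tau_A}$.

On $\mathcal W_-$ we have $|u-u(\ominus)|\le1/n$. By the strong Markov property and $st_0\to0$, condition (8.1) holds with $u_-=u(\ominus)$ and $u_+=1$. Outside $A$ we have $\mathcal Lu=su$. By Lemma 6.1 and (2.5),
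$$\mathcal E(u,g)=\mu[(1-g)\mathcal Lu]=sZ_-\big(u_-+o_P(1)\big)=z\,\mathsf c_nu_-+o_P(1).$$
Compare this with (8.2) and let $\varepsilon\to0$. We obtain $1-u_-=zu_-+o_P(1)$, that is,
$$\mathbf E_\ominus e^{-z\tau_A/T_n}\to\frac1{1+z}\quad\text{in probability}. \tag{8.3}$$

So the law of $\tau_A/T_n$ converges in probability to the standard exponential law. Take $A=\{m\ge b\}$. By monotonicity, $t\mapsto\mathbf P_\ominus(\tau>t)$ is submultiplicative, so the tails are uniformly exponential. Hence $\mathbf E_\ominus\tau/T_n\to1$ in probability. This proves (i) and (ii).

### 8.3 Part (iii)

Since $T_n$ does not depend on $b$, we may choose $b$ with $V(b)<\Delta_0$. Let $S=\{m<b\}$. By Lemma 6.1 and (2.5), the conditioned measures $\mu_S$ and $\mu_{S^c}$ give mass $1-o_P(1)$ to $\mathcal W_-$ and $\mathcal W_+$, respectively.

The normalized stationary autocorrelation of $1_S$ is
$$a(t)=\mathbf P_{\mu_S}(\xi_t\in S)-\mathbf P_{\mu_{S^c}}(\xi_t\in S).$$
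We have the standard inequalities
$$a(t)\le e^{-t\,\mathrm{gap}(\mathcal L)}\le\bar d(t)\le\mathbf P(\xi^\ominus_t\ne\xi^\oplus_t).$$
It therefore suffices to show that, at time $tT_n$, the left end is at least $e^{-\iota t}-o_P(1)$ and the right end is at most $e^{-\iota t}+o_P(1)$.

*The case $h>0$.* We have $\phi(m)-\phi(-m)=2hm$ and $m_-<0$. So the global maximum of $\phi$ is attained only at $m_+$, and $\mu(S)/\mu(S^c)\to0$. Hence
$$a(tT_n)\ge\mathbf P_\ominus(\tau>tT_n)-o_P(1)=e^{-t}-o_P(1).$$
Once $\xi^\ominus$ enters $\mathcal W_+$, it coalesces with $\xi^\oplus$ within time $t_0$, with probability at least $1-1/n$. The upper bound follows from (8.3) with $A=\mathcal W_+\cap\{m\ge b\}$.

*The case $h=0$.* Now $Z_+=Z_-$. With $s=z/T_n$, let $u=s(s-\mathcal L)^{-1}1_{\mathcal W_+}$. As before, (8.1) holds, this time with $u_-=u(\ominus)$ and $u_+=u(\oplus)$.

We have $\mathcal Lu=s(u-1_{\mathcal W_+})$ and $\mathcal E(u,g)=\mu[(1-g)\mathcal Lu]=-\mu[g\mathcal Lu]$. Together with (8.2), this gives
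$$u_+-u_-=zu_-+o_P(1)=z(1-u_+)+o_P(1).$$
So $u_-\to1/(z+2)$. The function $t\mapsto\mathbf P_\ominus(\xi_t\in\mathcal W_+)$ is nondecreasing, so convergence of its Laplace transform implies
$$\mathbf P_\ominus(\xi_{tT_n}\in\mathcal W_+)\to\tfrac12(1-e^{-2t}).$$
The same argument gives the same limit for $\mathbf P_\oplus(\xi_{tT_n}\in\mathcal W_-)$.

In the monotone coupling these two events are disjoint. After either one, coalescence occurs within time $t_0$ with probability at least $1-1/n$. This gives the upper bound $e^{-2t}+o_P(1)$.

For the lower bound, note that chains started from $\mu_S$ or $\mu_{S^c}$ have bounded density with respect to the Gibbs measure at all times. So in $a(t)$ we may replace $S$ by $\mathcal W_-$ and $S^c$ by $\mathcal W_+$, at a cost $o_P(1)$. By the definition of $\mathcal W_\pm$, we may also replace the two initial laws by $\ominus$ and $\oplus$. Hence $a(tT_n)\to e^{-2t}$. ∎
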